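\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}
\newenvironment{knownresult}[1]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries #1.}]\itshape}{\end{trivlist}}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{A half-space law for harmonic measure\\ and unavoidable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hansen and Netuka have shown that every domain in $\R^d$, $d\ge2$, contains extremely small sets which Brownian motion cannot avoid. We study the opposite question. How much of the space around the point where Brownian motion first meets a closed set $K$ can be occupied by $K$?

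The answer is one half, for every $K$ and every $d$, and it holds in the sense of Dini. For almost every $x$ with respect to harmonic measure, the deficit $\int_r^1\bigl(\frac12-|K\cap B(x,s)|/|B(x,s)|\bigr)\,ds/s$ is bounded from below as $r\to0$. It even dominates a square function of Carleson's type, up to an exponentially integrable error. Harmonic measure is rectifiable on the set where the deficit does not tend to infinity.

This extends the volume criterion of Beurling and Dahlberg for unavoidable sets to arbitrary bounded domains. Tsirelson's theorem on triple points and the two-phase theorem of Azzam, Mourgoglou, Tolsa and Volberg are immediate consequences.
\end{abstract}

\section{Introduction and main results}

In what follows, $U$ is a domain (a non-empty connected open set) in $\R^d$, $d\ge2$, and $K:=\R^d\setminus U$. No regularity of any kind is assumed. The harmonic measure $\mu_y^U$ is the distribution of the point where Brownian motion, started at $y\in U$, first meets $K$. Its total mass may be less than one if $U$ is unbounded. A relatively closed set $A\subset U$ is \emph{unavoidable} if $\mu_y^{U\setminus A}(A)=1$ for all $y\in U\setminus A$.

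Hansen and Netuka \cite{HN} determined how small such a set can be. Improving results of Gardiner/Ghergu \cite{GG} and Pres \cite{Pres}, they constructed in every domain an unavoidable union of disjoint closed balls, the \emph{bubbles}, whose capacities only just fail to be summable (see also \cite{HN2}). At the other end, one may ask which size \emph{forces} a set to be unavoidable. For the ball an answer is given by the work of Beurling \cite{Beu}, Maz'ya \cite{Maz} and Dahlberg \cite{Dah} on minimal thinness.

\begin{knownresult}{THEOREM A}
A relatively closed subset $A$ of the open unit ball is unavoidable provided that $\int_A|y-x|^{-d}\,dy=\infty$ for almost every $x$ on the unit sphere.
\end{knownresult}

For bubbles with radii comparable to their distance from the sphere this condition is also necessary \cite{GG,Pres}. In an arbitrary domain there is no reason to separate $A$ from the complement of the domain. The question then becomes: how large can $K$ be near the points which carry harmonic measure?

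It is known that harmonic measure is singular with respect to volume. Indeed, its dimension is at most $1$ in the plane (Jones/Wolff \cite{JW}) and is bounded away from $d$ in general (Bourgain \cite{Bou}; see \cite{ABG} for recent explicit bounds). If $K$ has lower density greater than $1/2$ at a point, then Carleman's method shows that the local dimension of harmonic measure at this point exceeds $d-1$. So in the plane such points form a null set. For $d\ge3$ this argument breaks down, since Wolff \cite{Wol} found harmonic measures of dimension greater than $d-1$.

More is known if $K$ contains further domains which share their harmonic measure with $U$. The next result is due to Tsirelson \cite{Tsi}, who obtained it from a study of Brownian filtrations; Tolsa/Volberg \cite{TV} gave a proof by blow-up.

\begin{knownresult}{THEOREM B}
If $\mu_1,\mu_2,\mu_3$ are harmonic measures of three pairwise disjoint domains, then $\mu_1\wedge\mu_2\wedge\mu_3=0$.
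\end{knownresult}

For two domains there is the following theorem of Bishop \cite{Bis} ($d=2$) and of Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV} ($d\ge3$). The proof in \cite{AMTV} depends on deep results about Riesz transforms. By a rectifiable set we mean a countable union of Lipschitz images of subsets of $\R^{d-1}$.

\begin{knownresult}{THEOREM C}
If harmonic measures of two disjoint domains are mutually absolutely continuous on a Borel set $F$, then $F$ contains a rectifiable set of full harmonic measure on which they are equivalent to Hausdorff measure $\mathcal H^{d-1}$.
\end{knownresult}

We shall prove one inequality for a single, arbitrary domain which answers our question and leads to all three theorems. For a Borel set $E\subset\R^d$ and an open ball $B(x,r)$, let
\[
\theta_E(x,r):=\frac{|E\cap B(x,r)|}{|B(x,r)|},\qquad
\ve_E(x,r):=\min_H\theta_{E\sd H}(x,r),
\]
where $|\cdot|$ denotes volume and $H$ ranges over the half-spaces with $x\in\partial H$. We define the \emph{deficit} and the \emph{square function} of $E$ by
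\[
D_E(x,r):=\int_r^1\Bigl(\frac12-\theta_E(x,s)\Bigr)\frac{ds}s,\qquad
T_E(x,r):=\int_r^1\ve_E(x,s)^2\,\frac{ds}s .
\]
Note that the first integrand may have either sign. After a translation and a dilation we may assume that $B(0,1)\subset U$, and we write $\mu:=\mu_0^U$.

\begin{theorem}\label{main}
There are constants $a,C>0$, depending only on $d$, such that, for every domain $U\supset B(0,1)$ and every $L>0$,
\begin{equation}\label{maineq}
\mu\bigl(\{x\colon D_K(x,r)<a\,T_K(x,r)-L\ \text{ for some }r\in(0,1)\}\bigr)\le Ce^{-aL}.
\end{equation}
In particular, for $\mu$-almost every $x$,
\begin{equation}\label{half}
\inf_{0<r<1}D_K(x,r)>-\infty\qquad\text{and}\qquad\liminf_{r\to0}\theta_K(x,r)\le\frac12 .
\end{equation}
\end{theorem}

So a closed set, seen from the point of first contact, is never fatter than a half-space on the average over the scales, and every deviation from a half-space has to be paid for by a loss of volume. Smooth domains show that $1/2$ cannot be lowered. The points near an edge of a cube show that the decay in (\ref{maineq}) cannot be faster than exponential.

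The statement (\ref{half}) does not depend on our normalization. It yields the following criterion.

\begin{corollary}\label{unav}
Let $U$ be a bounded domain and let $A\subset U$ be relatively closed. Suppose that
\begin{equation}\label{crit}
\sup_{0<r<1}\int_r^1\Bigl(\theta_{A\cup K}(x,s)-\frac12\Bigr)\frac{ds}s=\infty
\end{equation}
for almost every $x\in\partial U$ with respect to harmonic measure for $U$. Then $A$ is unavoidable.
\end{corollary}

If $U$ is the unit ball, then $\theta_K(x,s)=\frac12+O(s)$ on $\partial U$. By Fubini's theorem, (\ref{crit}) is then precisely the condition in Theorem A.

Our second theorem describes harmonic measure where the deficit is small.

\begin{theorem}\label{rigid}
Let $U\supset B(0,1)$ be a domain.
\begin{itemize}
\item[\rm(a)] The set $F$ of all $x\in\partial U$ with $\liminf_{r\to0}D_K(x,r)<\infty$ contains a rectifiable Borel set $F_0$ such that $\mu(F\setminus F_0)=0$ and $\mu$ is equivalent to $\mathcal H^{d-1}$ on $F_0$.
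\item[\rm(b)] For $\mu$-almost every $x$ such that $D_K(x,r)=o(\log(1/r))$ as $r\to0$,
\[
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=d-1.
\]
\end{itemize}
\end{theorem}

Thus the deficit tends to $+\infty$ almost everywhere with respect to the non-rectifiable part of any harmonic measure. Moreover, $K$ has lower density strictly less than $1/2$ at almost every point where the local dimension is not $d-1$, be it smaller or larger. The converse of (a) fails, as the complement of a hyperplane shows.

Adding the deficits of disjoint domains we obtain Theorems B and C in a few lines, together with the following uniform estimate.

\begin{corollary}\label{two}
Let $U_1,U_2$ be disjoint domains with complements $K_1,K_2$, and let $B(y_i,1)\subset U_i$, $\mu_i:=\mu_{y_i}^{U_i}$. Then, for every $L>0$,
\[
(\mu_1\wedge\mu_2)\bigl(\{x\colon T_{K_1}(x,0)+T_{K_2}(x,0)>2L/a\}\bigr)\le2Ce^{-aL}.
\]
\end{corollary}

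We close the introduction with an outline of the proofs. Integrating $\theta_E-\frac12+a\ve_E^2$ over all scales we get a function $\Phi_E$ on the boundary of a smooth set $E$. The crucial inequality (Section \ref{s-funct}) concerns its first variation. Before proving it, we show by comparing a set with one of its translates why the number $1/2$ should be expected (Section \ref{s-one}). The crucial inequality is purely geometric, and its constants do not depend on the smoothness of $E$ (Sections \ref{s-flat} and \ref{s-crucial}). It implies that suitable averages of $\Phi$ over the level sets of a Green function are monotone (Section \ref{s-mono}). To reach arbitrary domains, and to get the supremum over $r$ in (\ref{maineq}), we cover the exceptional set by finitely many bubbles (Section \ref{s-main}). Theorem \ref{rigid} is proved in Section \ref{s-rigid}.

Several ingredients have known relatives. Monotone quantities on level sets of Green functions appear in \cite{Col,AM}, where they are local. The deficit is a nonlocal mean curvature of order zero (cf.\ \cite{CRS}), and the squared differences of normals which produce our gain occur in the second variation of nonlocal perimeters \cite{DPW}. The function $T_E$ is a solid version of the Carleson square function of Fleschler, Tolsa and Villa \cite{FTV}.

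\section{The functional and the crucial inequality}\label{s-funct}

From now on $c,C,C_0,C_1,\dots$ denote strictly positive constants which depend only on $d$; the values of $c$ and $C$ may change from line to line. For Borel sets $E,E'$, the definitions give
\begin{gather}
|\theta_E-\tfrac12|\le\ve_E\le\tfrac12,\qquad |\ve_E-\ve_{E'}|\le\theta_{E\sd E'},\label{basic}\\
\ve_E(x,s)\le2^d\ve_E(x,s')\quad\text{if }s\le s'\le2s.\label{doubl}
\end{gather}
Given $a\in(0,\frac12]$, we define
\[
f_E:=\theta_E-\tfrac12+a\,\ve_E^2 .
\]
Then $|f_E|\le2\ve_E\le1$. By (\ref{basic}), $|\ve_E^2-\ve_{E'}^2|\le\theta_{E\sd E'}$, and hence
\begin{equation}\label{incr}
f_E\le f_{E'}\quad\text{if }E\subset E'.
\end{equation}
Translating the half-space together with the center of the ball we see that
\begin{equation}\label{lip}
\theta_E(\cdot,r),\ \ve_E(\cdot,r),\ f_E(\cdot,r)\quad\text{are Lipschitz with constant }C_0/r .
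\end{equation}
Let $w(r):=\min\{1,1/r\}$ and $m(dr):=w(r)\,dr/r$ on $(0,\infty)$. If $\ve_E(x,r)=O(r)$ as $r\to0$, we may define
\[
\Phi_E(x):=\int_0^\infty f_E(x,r)\,m(dr).
\]

We call a closed set $E$ \emph{smooth} if its boundary $\Sigma$ is a non-empty compact $C^\infty$-hypersurface having $E$ on exactly one side. Here $\Sigma$ may be disconnected and $E$ may be unbounded. Let $\sigma$ be the surface measure on $\Sigma$ and $\nu_x$ the outer unit normal of $E$ at $x\in\Sigma$. For a smooth function $p>0$ on $\Sigma$ and $x,y\in\Sigma$, let
\begin{align*}
V(x,y)&:=p(x)/p(y)-\nu_x\cdot\nu_y,\\
\Lambda(x,r)&:=\frac1{|B(x,r)|}\int_{B(x,r)}\bigl(V(x,y)-2a\,\ve_E(x,r)\,|V(x,y)|\bigr)\,d\sigma(y).
\end{align*}
If $\Sigma$ moves with normal speed $1/p$, then $V(x,y)/p(x)$ is the normal speed at $y$ seen by an observer who moves with $x$.

Up to an error $O(|y-x|^2)$, the function $V(x,\cdot)$ is a linear form in $y-x$. Moreover, $\int_{B(x,r)}(y-x)\,d\sigma(y)=O(r^{d+1})$. So, uniformly in $x\in\Sigma$ and $r>0$, but with constants depending on $E$ and $p$,
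\begin{equation}\label{dom}
\begin{gathered}
r^{-d}\int_{B(x,r)}V(x,\cdot)\,d\sigma=O(\min\{r,1\}),\\
r^{-d}\int_{B(x,r)}|V(x,\cdot)|\,d\sigma=O(1),\qquad \ve_E(x,r)=O(\min\{r,1\}).
\end{gathered}
\end{equation}
In particular, the integral in the following proposition converges absolutely.

\begin{proposition}\label{heart}
There exists $a=a(d)\in(0,\frac12]$ with the following property. If $E$ is a smooth set, $p>0$ is smooth on $\Sigma$, and $\gamma\colon\Sigma\to(0,\infty)$ satisfies
\begin{equation}\label{gam}
|\log\gamma(x)-\log\gamma(y)|\le a\,|\Phi_E(x)-\Phi_E(y)|,\qquad x,y\in\Sigma,
\end{equation}
then
\[
\int_\Sigma\gamma(x)\int_0^\infty\max\{\Lambda(x,r),-C_0/r\}\,m(dr)\,d\sigma(x)\ge0 .
\]
\end{proposition}

The proof is given in Section \ref{s-crucial}. No constant will depend on $a$ until $a$ is fixed at the end of that proof.

\section{A first estimate using one translation}\label{s-one}

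The next result will not be needed later on, but it explains the constant $1/2$. Comparing with translates is a familiar device for nonlocal minimal surfaces \cite{CSV}, and it is related to the $L^1$-stability of the Hele-Shaw flow \cite{AK}.

\begin{proposition}
Let $d\ge3$, let $E$ be compact with Newtonian equilibrium measure $\lambda_E$, and let $r>0$. Then
\[
\int\theta_E(x,r)\,d\lambda_E(x)\le\tfrac12\capa E .
\]
\end{proposition}

\begin{proof}
If smooth compact sets $E_n$ decrease to $E$, then $\theta_E\le\theta_{E_n}$ and $\lambda_{E_n}\to\lambda_E$ weakly. So we may assume that $E$ is smooth. By Fubini's theorem, $\lambda_E(\partial E+v)=0$ for almost every $v\in\R^d$, and then $\lambda_E$ and $\lambda_{E+v}$ are mutually singular. The equilibrium measure of $E\cap(E+v)$ is the balayage of each of them on this set. Hence it dominates both restrictions to $E\cap(E+v)$, and therefore their sum. Thus
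\[
\lambda_E(E+v)+\lambda_E(E-v)\le\capa\bigl(E\cap(E+v)\bigr)\le\capa E .
\]
It remains to average over $v\in B(0,r)$.
\end{proof}

A bound for the mean at each scale does not prevent the sum over the scales from oscillating without bound, like a random walk. It is the weight $\gamma$ in Proposition \ref{heart} which will exclude this.

\section{Flatness of smooth sets}\label{s-flat}

In this section and the next one $E$ is a smooth set, and we omit the index $E$. For $x\in\Sigma$ and $r>0$, we define $b,\tilde\beta\ge0$ by
\[
b(x,r)^2:=r^{1-d}\int_{B(x,r)}|\nu_y-\nu_x|^2\,d\sigma(y),\qquad
\tilde\beta(x,r)^2:=\int_0^{8r}\Bigl(\frac rs\Bigr)^{1/2}b(x,s)^2\,\frac{ds}s .
\]
The function $\tilde\beta$ is continuous, $\tilde\beta(x,r)=O(r)$ as $r\to0$, and $r^{-1/4}\tilde\beta(x,r)$ is increasing in $r$. Since $\nu$ is not constant, $\tilde\beta(x,r)\to\infty$ as $r\to\infty$. So there is a unique radius $\ell(x)>0$ with $\tilde\beta(x,\ell(x))=1$. Let
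\[
\beta:=\min\{\tilde\beta,1\},\qquad n(x,r):=\log^+\frac r{\ell(x)} .
\]
If $s\le r\le\ell(x)$, then $\beta(x,s)\le(s/r)^{1/4}\beta(x,r)$. Consequently, for every $r>0$,
\begin{equation}\label{dini}
\int_0^r\beta(x,s)\,\frac{ds}s\le4\beta(x,r)+n(x,r).
\end{equation}

\begin{lemma}\label{area}
If $r\le\ell(x)$ and $s\le4r$, then
\begin{equation}\label{ar1}
\sigma(B(x,s))\le Cs^{d-1},\qquad\int_{B(x,s)}|\nu_y-\nu_x|\,d\sigma(y)\le C\beta(x,r)\,s^{d-1}.
\end{equation}
Moreover, for all $y\in\R^d$ and $0<s\le r$,
\begin{equation}\label{ar2}
\sigma\bigl(\{x\in\Sigma\cap B(y,r)\colon\ell(x)\ge s\}\bigr)\le Cr^d/s .
\end{equation}
\end{lemma}

\begin{proof}
We have $b(x,s')^2\ge2^{1-d}b(x,s)^2$ for $s\le s'\le2s$, and hence $b(x,s)\le C\beta(x,r)\le C$. The divergence theorem on $E\cap B(x,s)$ shows that $|\int_{B(x,s)}\nu\,d\sigma|\le Cs^{d-1}$. Integrating the identity
\begin{equation}\label{unit}
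1=\nu_x\cdot\nu_y+\tfrac12|\nu_x-\nu_y|^2
\end{equation}
we obtain the first inequality in (\ref{ar1}). The second one follows by the Cauchy--Schwarz inequality. Finally, the set in (\ref{ar2}) is covered by at most $C(r/s)^d$ balls of radius $s$ having their centers in this set.
\end{proof}

Let $H_x:=\{y\in\R^d\colon(y-x)\cdot\nu_x\le0\}$.

\begin{lemma}\label{flat}
For all $x\in\Sigma$ and $r>0$, $\theta_{E\sd H_x}(x,2r)\le C\beta(x,r)$. In particular, $\ve(x,r)\le C\beta(x,r)$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $\nu_x=e_d$. It suffices to prove the bound $C\delta$ for every $\delta$ with $\beta(x,r)<\delta<c$, where $c<1$ is small. In particular, $r<\ell(x)$.

For $0<s\le2r$, let $B_s'$ be the ball of center $0$ and radius $s$ in $\R^{d-1}$, let $Z_s:=B_s'\times(-s,s)\subset B(0,2s)$, and
\[
u(y'):=-s+\int_{-s}^s1_E(y',t)\,dt,\qquad y'\in B_s'.
\]
If $\xi$ is a smooth horizontal vector field depending only on $y'$, with compact support in $B_s'$, then $\int u\operatorname{div}\xi\,dy'=\int_{Z_s}\xi\cdot(\nu-e_d)\,d\sigma$. So, by (\ref{ar1}), the total variation of $u$ is at most $C\delta s^{d-1}$. By Poincar\'e's inequality, $\int_{B'_s}|u-h_s|\,dy'\le C\delta s^d$, where $h_s\in[-s,s]$ is the mean of $u$.

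Again by (\ref{ar1}), the projection of $\{y\in\Sigma\cap Z_s\colon\nu_y\cdot e_d\le0\}$ to $B_s'$ has measure at most $C\delta s^{d-1}$. If $y'$ is not in this projection, the segment $\{y'\}\times(-s,s)$, traversed upwards, can meet $\Sigma$ only by leaving $E$. Hence its part in $E$ is given by $t\le u(y')$. Therefore
\begin{equation}\label{cyl}
|(E\sd\{y_d\le h_s\})\cap Z_s|\le C\delta s^d .
\end{equation}

Let $h_s^*$ be the point of $[-s/2,s/2]$ nearest to $h_s$. Comparing (\ref{cyl}) for $s$ and $s/2$ we get $|h_s^*-h_{s/2}|\le C_1\delta s$. We may assume that $4C_1\delta<1$. If $|h_{s/2}|\le C_1\delta s$, then $|h_s^*|\le2C_1\delta s<s/2$, and hence $h_s=h_s^*$. So the inequality $|h_s|\le2C_1\delta s$ passes from $s/2$ to $s$. It holds for small $s$, since $h_s=O(s^2)$. Thus it holds for $s=2r$, and (\ref{cyl}) finishes the proof.
\end{proof}

To estimate the oscillation of $\Phi$ we introduce
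\[
q(x,r):=\beta(x,r)+\int_r^\infty\frac rs\,\beta(x,s)\,m(ds)\ \le\ 2 .
\]

\begin{lemma}\label{osc}
If $x,y\in\Sigma$ and $|x-y|<r$, then
\[
|\Phi(x)-\Phi(y)|\le C\bigl(q(x,r)+q(y,r)+n(x,r)+n(y,r)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\beta_s:=\beta(x,s)+\beta(y,s)$. By (\ref{dini}), it suffices to show that
\begin{equation}\label{fdiff}
|f(x,s)-f(y,s)|\le C\min\{1,r/s\}\,\beta_s,\qquad s>0.
\end{equation}
For $s\le r$ this follows from $|f|\le2\ve$ and Lemma \ref{flat}. For $s>\max\{r,\ell(x)\}$ it follows from (\ref{lip}), since then $\beta_s\ge1$.

So let $r<s\le\ell(x)$. By (\ref{lip}) and Lemma \ref{flat}, $|\ve(x,s)^2-\ve(y,s)^2|\le C\beta_sr/s$. Since $B(y,r)\subset B(x,2r)$, Lemma \ref{flat} also yields
\[
c\,\frac{|(y-x)\cdot\nu_x|}r\le|\theta_{H_x}(y,r)-\tfrac12|\le\theta_{E\sd H_x}(y,r)+\ve(y,r)\le C\beta_r\le C\beta_s .
\]
The gradient of $\theta(\cdot,s)$ at $z$ equals $-|B(z,s)|^{-1}\int_{B(z,s)}\nu\,d\sigma$ for almost every $z$. Hence, by (\ref{ar1}),
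\begin{align*}
|\theta(x,s)-\theta(y,s)|&\le Cs^{-d}\int_{B(x,2s)}|\nu\cdot(y-x)|\,d\sigma\\
&\le Cs^{-d}\int_{B(x,2s)}\bigl(r|\nu-\nu_x|+|(y-x)\cdot\nu_x|\bigr)\,d\sigma\le C\beta_s\,\frac rs .
\end{align*}
This proves (\ref{fdiff}).
\end{proof}

All gains and losses in the next section will be measured by the finite quantity
\[
J(x):=\int_0^\infty\frac{\beta(x,r)^2}r\,m(dr).
\]

\begin{lemma}\label{J}
For every $x\in\Sigma$,
\[
\frac{w(\ell(x))}{\ell(x)}+\int_0^\infty\frac{q(x,r)^2}r\,m(dr)\le CJ(x),\qquad
J(x)\le C\int_0^{8\ell(x)}\frac{b(x,s)^2}s\,m(ds).
\]
\end{lemma}

\begin{proof}
The bound for $w(\ell(x))/\ell(x)$ holds because $\beta(x,\cdot)=1$ on $[\ell(x),2\ell(x)]$. For the term containing $q$ we use $w\le1$ and Hardy's inequality
\[
\int_0^\infty\Bigl(\int_r^\infty u(s)\,\frac{ds}s\Bigr)^2dr\le4\int_0^\infty u(s)^2\,ds
\]
with $u(s):=\beta(x,s)w(s)/s$. Finally,
\[
\beta(x,r)^2\le\int_0^{8\min\{r,\ell(x)\}}\Bigl(\frac rs\Bigr)^{1/2}b(x,s)^2\,\frac{ds}s,\qquad
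\int_{s/8}^\infty\Bigl(\frac rs\Bigr)^{1/2}\frac{m(dr)}r\le C\,\frac{w(s)}s ,
\]
and the last assertion follows by Fubini's theorem.
\end{proof}

\section{Proof of the crucial inequality}\label{s-crucial}

Let $0<\tau\le\frac12$ and $a:=\tau^2$. At radii larger than $\ell(x)$ we have no control of the area of $\Sigma$ near $x$. We therefore switch these radii off, slowly, by the factor
\[
\chi(x,r):=e^{-\tau n(x,r)}\in(0,1].
\]
Clearly,
\begin{equation}\label{mix}
\max\{\Lambda,-C_0/r\}\ge\chi\Lambda-C_0(1-\chi)/r .
\end{equation}
Since $1-\chi\le\tau n$, Lemma \ref{J} shows that
\begin{equation}\label{drop}
\int_0^\infty\frac{1-\chi(x,r)}r\,m(dr)\le\tau\,\frac{w(\ell(x))}{\ell(x)}\le C\tau J(x).
\end{equation}

For the moment we fix $r>0$. For $x,y\in\Sigma$, let
\[
g_{xy}:=\gamma(x)\,\chi(x,r)\,\bigl(1-2a\,\ve(x,r)\sgn V(x,y)\bigr).
\]
The last factor lies in $[\frac12,\frac32]$, and
\[
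\int\gamma\chi\Lambda\,d\sigma=\frac1{|B(0,r)|}\iint_{|x-y|<r}g_{xy}V(x,y)\,d\sigma(x)\,d\sigma(y).
\]
Now we eliminate $p$ by symmetrization. We have
\[
g_{xy}\,\frac{p(x)}{p(y)}+g_{yx}\,\frac{p(y)}{p(x)}\ge2\sqrt{g_{xy}g_{yx}},
\]
and hence, by (\ref{unit}),
\[
g_{xy}V(x,y)+g_{yx}V(y,x)\ge\tfrac12(g_{xy}+g_{yx})|\nu_x-\nu_y|^2-\bigl(\sqrt{g_{xy}}-\sqrt{g_{yx}}\bigr)^2 .
\]
The last square is at most
\[
R(x,y,r):=\max\{g_{xy},g_{yx}\}\,\log^2(g_{xy}/g_{yx}),
\]
which is symmetric in $x$ and $y$. Therefore
\begin{equation}\label{gainloss}
\int\gamma\chi\Lambda\,d\sigma\ge\frac cr\int\gamma\chi\,b^2\,d\sigma-\frac C{r^d}\iint_{|x-y|<r,\ \ell(y)\le\ell(x)}R\,d\sigma(x)\,d\sigma(y).
\end{equation}
We shall integrate (\ref{gainloss}) with respect to $m(dr)$. Since $\chi(x,r)\ge1/8$ for $r\le8\ell(x)$, the first term on the right contributes at least $c\int\gamma J\,d\sigma$, by Lemma \ref{J}.

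To estimate the second term, let $|x-y|<r$ and $\ell(y)\le\ell(x)$. We write
\[
n:=n(y,r),\qquad j:=n(y,r)-n(x,r)\in[0,n],\qquad\bar q:=q(x,r)+q(y,r)\le4 .
\]
By (\ref{gam}), Lemma \ref{osc}, and the inequality $\ve\le C\beta\le Cq$,
\begin{equation}\label{logs}
\Bigl|\log\frac{\gamma(x)}{\gamma(y)}\Bigr|\le C_2a(\bar q+n),\qquad
\Bigl|\log\frac{g_{xy}}{g_{yx}}\Bigr|\le Ca(\bar q+n)+\tau j .
\end{equation}

\emph{Case 1: $r\le\ell(y)$.} Then $n=j=0$, and $\gamma(x)$, $\gamma(y)$ are comparable. So
\[
R\le Ca^2\bigl(\gamma(x)q(x,r)^2+\gamma(y)q(y,r)^2\bigr).
\]
Since $r\le\ell(y)\le\ell(x)$, the first inequality in (\ref{ar1}) applies to both $B(x,r)$ and $B(y,r)$. We use it to integrate over the other variable in each of the two terms. By Lemma \ref{J}, the total loss from this case is at most
\[
Ca^2\int\gamma(x)\int_0^\infty\frac{q(x,r)^2}r\,m(dr)\,d\sigma(x)\le Ca^2\int\gamma J\,d\sigma .
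\]

\emph{Case 2: $r>\ell(y)$}, that is, $r=e^n\ell(y)$ with $n>0$. Let us assume that $C_2\tau\le\frac12$. Then $\gamma(x)\le C\gamma(y)e^{\tau n/2}$. Further, $\chi(y,r)\le\chi(x,r)=e^{\tau(j-n)}$. So, by (\ref{logs}),
\[
R\le C\gamma(y)\,e^{\tau j-\tau n/2}\bigl(a^2(1+n)^2+\tau^2j^2\bigr).
\]
We fix $y$ and $r$. If $k$ is an integer, $0\le k\le n$, and $k\le j<k+1$, then $\ell(x)\ge e^k\ell(y)$. By (\ref{ar2}), these points $x\in B(y,r)$ form a set of measure at most $Cr^de^{-k}/\ell(y)$. Summing over $k$ and using $\tau\le\frac12$ we get
\[
r^{-d}\int_{|x-y|<r,\ \ell(x)\ge\ell(y)}R\,d\sigma(x)\le C\,\frac{\gamma(y)}{\ell(y)}\,e^{-\tau n/2}\bigl(a^2(1+n)^2+\tau^2\bigr).
\]
For $r>\ell(y)$ we have $m(dr)\le w(\ell(y))\,dn$. So, by Lemma \ref{J}, the total loss from this case is at most
\[
C\,(a^2\tau^{-3}+\tau)\int\gamma(y)\,\frac{w(\ell(y))}{\ell(y)}\,d\sigma(y)\le C\tau\int\gamma J\,d\sigma .
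\]

Together with (\ref{mix}) and (\ref{drop}) these estimates show that the integral in Proposition \ref{heart} is at least $(c-C\tau)\int\gamma J\,d\sigma$. We choose $\tau=\tau(d)$ so small that $C\tau\le c$ and $C_2\tau\le\frac12$. This proves the proposition. From now on $a=\tau^2$ is fixed.

\section{Monotonicity on level sets of a Green function}\label{s-mono}

Let $W$ be a bounded domain which contains $0$ and is regular for the Dirichlet problem. Let $G$ be its Green function with pole $0$, normalized by $-\Delta G=\delta_0$ on $W$ and extended by zero. For $\lambda\ge0$, let
\[
E_\lambda:=\{G\le\lambda\},\qquad\omega_\lambda:=\Delta(G-\lambda)^++\delta_0 .
\]
Then $\omega_\lambda$ is the harmonic measure at $0$ for the domain $\{G>\lambda\}$. It is a probability measure on $\ov W$, and it depends continuously on $\lambda\ge0$ in the weak topology.

On $W^*:=\{x\in W\setminus\{0\}\colon\nabla G(x)\ne0\}$ we define
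\begin{equation}\label{Psi}
\Psi(x):=\Phi_{E_{G(x)}}(x).
\end{equation}
The function $\Psi$ is continuous. Indeed, the sets $\Sigma_\lambda:=\{G=\lambda\}$, $\lambda>0$, have volume zero, so that $f_{E_{G(x)}}(x,r)$ is continuous in $x$. By Taylor's formula it is $O(\min\{r,1\})$, locally uniformly on $W^*$.

For $\lambda>0$, the measure $\omega_\lambda$ is carried by $W^*$. To see this, let $z\in\Sigma_\lambda$ be a critical point. For small $s$, we have $(G-\lambda)^+=O(s^2)$ on $B(z,2s)$, and hence $\omega_\lambda(B(z,s))=O(s^d)$, uniformly in $z$. Since these points form a compact set of volume zero, they form an $\omega_\lambda$-null set.

\begin{proposition}\label{mono}
Let $M\in\R$ and $\Gamma(t):=(1+e^{-a(t-M)})^{-1}$. Then the function
\[
I(\lambda):=\int\Gamma(\Psi)\,d\omega_\lambda
\]
is increasing (in the wide sense) on $(0,\infty)$.
\end{proposition}

\begin{proof}
Since $\Gamma$ is bounded and continuous, the preceding remarks show that $I$ is continuous. A real analytic function has only finitely many critical values on a compact set \cite{SS}. So the critical values of $G$ do not accumulate in $(0,\infty)$, and it suffices to show that the lower right derivative of $I$ is non-negative at every regular value $\lambda$.

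For such a value, $E:=E_\lambda$ is a smooth set. With $p:=|\nabla G|$ we have $\nu=\nabla G/p$ and $\omega_\lambda=p\sigma$. Let $x\mapsto x_h$ be the flow of the field $\nabla G/|\nabla G|^2$. For small $h>0$ it maps $\Sigma_\lambda$ onto $\Sigma_{\lambda+h}$. Since $\nabla G$ is divergence free, it maps $\omega_\lambda$ to $\omega_{\lambda+h}$. Thus
\begin{equation}\label{Ih}
I(\lambda+h)=\int\Gamma(\Psi(x_h))\,p(x)\,d\sigma(x).
\end{equation}

We fix $x\in\Sigma_\lambda$ and put $E^h:=E_{\lambda+h}-x_h$, so that $\Psi(x_h)=\int f_{E^h}(0,r)\,m(dr)$. At the point $y-x_t$, where $y\in\Sigma_{\lambda+t}$, the boundary of $E^t$ moves with outer normal speed
\[
\frac1{p(y)}-\frac{\nu_{x_t}\cdot\nu_y}{p(x_t)}=\frac{V(x_t,y)}{p(x_t)} .
\]
Therefore
\[
\theta_{E^h}(0,r)-\theta_{E^0}(0,r)=\frac1{|B(0,r)|}\int_0^h\int_{\Sigma_{\lambda+t}\cap B(x_t,r)}\frac{V(x_t,y)}{p(x_t)}\,d\mathcal H^{d-1}(y)\,dt .
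\]
The same expression with $|V|$ in place of $V$ is an upper bound for $\theta_{E^h\sd E^0}(0,r)$, and hence for $|\ve_{E^h}(0,r)-\ve_{E^0}(0,r)|$. The estimates (\ref{dom}) hold uniformly for the levels near $\lambda$. So the quotients
\[
Q_h(x,r):=p(x)\,\frac{f_{E^h}(0,r)-f_{E^0}(0,r)}h
\]
are $O(\min\{r,1\})$, uniformly in $x$ and small $h$.

If $\sigma(\partial B(x,r))=0$, which excludes only countably many $r$, the inner integrals above are continuous at $t=0$. Using $\ve_{E^h}^2-\ve_{E^0}^2\ge-2\ve_{E^0}|\ve_{E^h}-\ve_{E^0}|$ we then obtain
\[
\liminf_{h\downarrow0}Q_h(x,r)\ge\Lambda(x,r).
\]
On the other hand, (\ref{incr}) and (\ref{lip}) give
\[
f_{E^h}(0,r)\ge f_E(x_h,r)\ge f_E(x,r)-C_0|x_h-x|/r .
\]
Since $|x_h-x|/h\to1/p(x)$, the same lower limit is at least $-C_0/r$.

Let $\gamma:=\Gamma'(\Phi_E)>0$. By (\ref{Ih}) and Fatou's lemma,
\[
\liminf_{h\downarrow0}\frac{I(\lambda+h)-I(\lambda)}h\ge\int\gamma(x)\int_0^\infty\max\{\Lambda(x,r),-C_0/r\}\,m(dr)\,d\sigma(x).
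\]
Since $|(\log\Gamma')'|\le a$, the function $\gamma$ satisfies (\ref{gam}), and Proposition \ref{heart} finishes the proof.
\end{proof}

Near the pole we have a universal bound.

\begin{lemma}\label{start}
If $B(0,\frac12)\subset W$, there exists $\lambda^*>0$ such that $\Sigma_{\lambda^*}\subset W^*$ and $\Psi\le C_3$ on $\Sigma_{\lambda^*}$.
\end{lemma}

\begin{proof}
On $W$ we have $G(x)=N(|x|)-u(x)$, where $N(|\cdot|)$ is the fundamental solution and $u(x):=\int N(|x-y|)\,d\omega_0(y)$. The first and second derivatives of $u$ are bounded by $C$ on $B(0,\frac14)$. Let $\rho=\rho(d)$ be small and $\lambda^*:=N(\rho)-u(0)$. Then $G>\lambda^*$ on $\ov B(0,\rho/2)$ and $0<G<\lambda^*$ on $\partial B(0,2\rho)$. By the maximum principle, $\Sigma_{\lambda^*}\subset\{\rho/2<|x|<2\rho\}$. On the larger annulus $\{\rho/4<|x|<4\rho\}$ we have $|\nabla G|\ge1$ and $|\nabla^2G|\le C$. By Taylor's formula, $\ve_{E_{\lambda^*}}(x,r)\le Cr$ for $x\in\Sigma_{\lambda^*}$, and the assertion follows.
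\end{proof}

\section{Main result for arbitrary domains}\label{s-main}

To prove Theorem \ref{main}, let $F\subset\partial U$ be a compact subset of the set in (\ref{maineq}) with $\mu(F)>0$. For every $z\in F$ there exists $r_z\in(0,1)$ such that
\begin{equation}\label{bad}
\int_{r_z}^1f_K(z,s)\,\frac{ds}s=a\,T_K(z,r_z)-D_K(z,r_z)>L .
\end{equation}
We cover $F$ by finitely many of the balls $B(z,r_z/2)$. Their closures will be our bubbles (they may overlap). Their union $A$ does not meet $B(0,\frac12)$.

Let $(U_k)$ be an exhaustion of $U$ by bounded regular open sets containing $B(0,\frac12)$. A Brownian path which leaves $U$ at a point of $F$ has met $A$ strictly before, and hence before leaving $U_k$, if $k$ is large. So we may fix $k$ such that, with probability at least $\mu(F)/2$, Brownian motion started at $0$ meets $A$ strictly before leaving $U_k$. The component $W$ of $U_k\setminus A$ containing $0$ is a bounded regular domain, and we use the notation of Section \ref{s-mono}.

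Let $P$ be the set of all points in $\partial W\cap U_k$ which belong to exactly one bubble. The intersection of two different spheres is polar, and therefore
\[
\omega_0(P)\ge\mu(F)/2 .
\]
Near a point of $P$, the set $W$ coincides with the exterior of a ball. By reflection and Hopf's lemma, $G|_W$ extends harmonically across the sphere, with non-vanishing gradient. Moreover, $E_\lambda\downarrow E_0=\R^d\setminus W$ as $\lambda\downarrow0$. So, as before, (\ref{Psi}) defines a continuous function on $W^*\cup P$, and this set is relatively open in $\ov W$. Since $\omega_\lambda\to\omega_0$ weakly, we conclude that
\begin{equation}\label{end}
\liminf_{\lambda\downarrow0}I(\lambda)\ge\int_P\Gamma(\Psi)\,d\omega_0 .
\end{equation}

Let $y\in P$, say $y\in\partial B(z,r_z/2)$. The set $E_0$ contains both $K$ and $\ov B(z,r_z/2)$. Hence, by (\ref{incr}) and (\ref{lip}),
\[
f_{E_0}(y,s)\ge
\begin{cases}
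-Cs/r_z,&\text{if }0<s\le r_z,\\
f_K(z,s)-C_0r_z/s,&\text{if }r_z<s<1,\\
-1,&\text{if }s\ge1 .
\end{cases}
\]
By (\ref{bad}), it follows that $\Psi\ge L-C_4$ on $P$.

We now take $M:=L-C_4$, so that $\Gamma(\Psi)\ge\frac12$ on $P$. By (\ref{end}), Proposition \ref{mono}, and Lemma \ref{start},
\[
\tfrac14\,\mu(F)\le I(\lambda^*)\le\Gamma(C_3)\le e^{a(C_3+C_4)}e^{-aL}.
\]
This proves (\ref{maineq}). Letting $L\to\infty$ we obtain the first part of (\ref{half}), which implies the second one. The proof of Theorem \ref{main} is complete.

\begin{proof}[Proof of Corollary \ref{unav}]
Let $y\in U\setminus A$ and let $U'$ be the component of $U\setminus A$ containing $y$. Its complement $K'$ contains $A\cup K$, so $D_{K'}\le D_{A\cup K}$. On $\partial U$ we have $\mu_y^{U'}\le\mu_y^U$. Hence, by (\ref{crit}), $\inf_rD_{K'}(x,r)=-\infty$ for $\mu_y^{U'}$-almost every $x\in\partial U$. By (\ref{half}), applied to $U'$, this means that $\mu_y^{U'}(\partial U)=0$. Since $U'$ is bounded, $\mu_y^{U'}(A)=1$.
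\end{proof}

\begin{proof}[Proof of Corollary \ref{two} and of Theorems B and C]
For two disjoint domains we have $\theta_{K_1}+\theta_{K_2}\ge1$, and hence
\begin{equation}\label{sum}
D_{K_1}+D_{K_2}\le0 .
\end{equation}
Outside the two exceptional sets in (\ref{maineq}) this gives $a(T_{K_1}+T_{K_2})\le2L$, proving Corollary \ref{two}. In the situation of Theorem C, (\ref{half}) and (\ref{sum}) show that both deficits are bounded at almost every point of $F$, and Theorem \ref{rigid}(a) applies.

For three pairwise disjoint domains, the sum of the densities $\theta_{K_i}$ is at least $2$. So the sum of the deficits is at most $-\frac12\log(1/r)$, and there is no point where all three are bounded from below. By (\ref{half}), this proves Theorem B.
\end{proof}

\section{Points with small deficit}\label{s-rigid}

For the proof of Theorem \ref{rigid} we may assume that $\mu\ne0$, so that $U$ has a Green function. We omit the index $K$.

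We shall use the following form of Carleman's estimate. Let $u\ge0$ be continuous and subharmonic on a neighborhood of $\ov B(x,R)$, and let $\vartheta(s)$ be the proportion of the sphere $\partial B(x,s)$ on which $u$ vanishes. Then
\begin{equation}\label{carl}
\sup_{B(x,r)}u\le C\exp\Bigl(-2\int_r^R\vartheta(s)\,\frac{ds}s\Bigr)\sup_{B(x,R)}u,\qquad0<r<R .
\end{equation}
For $d=2$ this follows from Tsuji's inequality \cite[Theorem III.67]{Tsu}. For $d\ge3$ it is Huber's inequality \cite{Hub}, combined with the theorem of Friedland and Hayman \cite{FH} that the characteristic constant of an open set occupying the proportion $1-\vartheta$ of a sphere is at least $2\vartheta$.

\begin{lemma}\label{upper}
There is a constant $C_U$ such that, for all $x\in\partial U$ and $0<r<\frac14$,
\[
\mu(B(x,r))\le C_U\,r^{d-1}e^{2D(x,r)} .
\]
\end{lemma}

\begin{proof}
Let $G_k$ be the Green functions with pole $0$ for an exhaustion of $U$ by bounded regular domains, extended by zero. They are uniformly bounded outside $B(0,\frac12)$. For almost every $s$, the proportion of $\partial B(x,s)$ which lies in $K$ is $\theta(x,s)+\frac sd\,\partial_s\theta(x,s)$. Its integral over $(2r,\frac12)$ with respect to $ds/s$ differs from $\frac12\log(1/r)-D(x,r)$ by a bounded amount. So (\ref{carl}) gives $G_k\le C_U\,re^{2D(x,r)}$ on $B(x,2r)$. It remains to note that $(\Delta G_k)(B(x,r))\le Cr^{d-2}\sup_{B(x,2r)}G_k$ and that $\Delta G_k\to\mu$ vaguely on $\R^d\setminus\{0\}$.
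\end{proof}

The next lemma follows the known principle that square summable flatness yields bi-Lipschitz parametrizations (see \cite{DT}; a much deeper result for spherical coefficients is proved in \cite{FTV}). In our setting there is a short direct argument.

\begin{lemma}\label{bilip}
The set $\{x\colon T(x,0)<\infty\}$ is a countable union of compact sets, each of which admits a bi-Lipschitz embedding into $\R^{d-1}$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth radial probability density with $\{\phi>0\}=B(0,8)$. We define
\[
g(y,r):=\int1_K(y+rz)\,\phi(z)\,dz-\tfrac12,\qquad S_r:=\{g(\cdot,r)=0\},
\]
and $v:=-(\partial_rg)\nabla g/|\nabla g|^2$, wherever the spatial gradient $\nabla g$ does not vanish. Then $g$ is constant along the solutions of $y'(r)=v(y(r),r)$.

Let $\eta=\eta(x,r):=\ve(x,10r)$, and let $\{y\colon(y-x)\cdot e>0\}$, $|e|=1$, be a minimizing half-space. If $K$ is replaced by this half-space, then $g$ becomes $\psi((y-x)\cdot e/r)$, where $\psi$ is a fixed smooth odd function with $\psi'>0$ on $(-8,8)$. For $y\in B(x,2r)$, the derivatives of order $k\le2$ in $(y,r)$ of these two functions differ by at most $C\eta r^{-k}$. If $\eta\le\eta_0(d)$, the implicit function theorem therefore shows that $S_r\cap B(x,r)$ is the part in $B(x,r)$ of the graph of a function $\kappa$ over the disc of center $x$ and radius $r$ orthogonal to $e$, and that
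\[
|\kappa|/r+|\nabla\kappa|+r|\nabla^2\kappa|\le C\eta,\qquad|v|\le C\eta\ \text{ on }S_r\cap B(x,r).
\]
Since $v$ is normal to $S_r$, it follows that
\begin{equation}\label{stretch}
|(v(y,r)-v(\tilde y,r))\cdot(y-\tilde y)|\le C\eta^2\,\frac{|y-\tilde y|^2}r,\qquad y,\tilde y\in S_r\cap B(x,r).
\end{equation}
Decreasing $\eta_0$ we may assume that $S_r$ meets $B(x,r/10)$ and that $|v|\le1/10$ on $S_r\cap B(x,r)$.

If $T(x,0)<\infty$, then $\eta(x,r)\to0$ as $r\to0$, by (\ref{doubl}). So our set is a countable union of compact sets $X$ such that, for some $R>0$, $\operatorname{diam}X\le R/2$ and
\[
\sup_{0<r\le R}\eta(x,r)\le\eta_0,\qquad\int_0^R\eta(x,r)^2\,\frac{dr}r\le1\qquad(x\in X).
\]
Let $x\in X$. A solution which starts at time $s<R$ in $S_s\cap B(x,s/10)$ exists up to time $R$ and stays in $S_r\cap B(x,r/10)$. Letting $s\to0$ along a suitable sequence we obtain a solution $y_x$ on $(0,R]$ with $y_x(r)\in S_r$ and $|y_x(r)-x|\le r/10$.

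Now let $x,\tilde x\in X$ and $\delta:=|x-\tilde x|>0$. At time $2\delta$, the distance between $y_x$ and $y_{\tilde x}$ lies in $[\delta/2,2\delta]$. For $2\delta\le r\le R$, both points are in $S_r\cap B(x,r)$. By (\ref{stretch}), the logarithm of their distance changes by at most $C\int_0^R\eta(x,r)^2dr/r\le C$ during this time. So $x\mapsto y_x(R)$ is a bi-Lipschitz map of $X$ into a Lipschitz graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Theorem \ref{main}, for $\mu$-almost every $x$ there exists $L_x<\infty$ such that
\begin{equation}\label{TD}
a\,T(x,r)\le D(x,r)+L_x,\qquad0<r<1 .
\end{equation}

(a) By (\ref{TD}), $T(x,0)<\infty$ for almost every $x\in F$. Let $X$ be one of the compact sets from Lemma \ref{bilip}, and let $\pi\colon X\to\R^{d-1}$ be a bi-Lipschitz embedding. By Lemma \ref{upper}, the image of $\mu|_{F\cap X}$ under $\pi$ has a finite lower derivative with respect to Lebesgue measure on $\R^{d-1}$ at every point of $\pi(F\cap X)$. Hence it is absolutely continuous \cite[Theorem 2.12]{Mat}. So, on the rectifiable Borel set $F\cap\{T(\cdot,0)<\infty\}$, the measure $\mu$ has a density with respect to $\mathcal H^{d-1}$. We take for $F_0$ the set where this density is strictly positive.

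(b) Let $Y$ be the set of all $x\in\partial U$ which satisfy (\ref{TD}) and $D(x,r)=o(\log(1/r))$. By Lemma \ref{upper}, the lower limit of $\log\mu(B(x,r))/\log r$ is at least $d-1$ on $Y$.

For the upper limit we fix an integer $N\ge1$, put $\delta:=2^{-N}$, and consider the half-open dyadic cubes of side $\delta^k$, $k\ge0$, in a fixed unit cube. Let $Q$ be one of them, with side $l$, and let $s:=2\sqrt d\,l$. We call a child of $Q$ \emph{flat} if it contains a point $x$ with $\ve(x,s)\le\delta$. If $x,y\in Q$ are two such points and $H$ is a minimizing half-space for $\ve(x,s)$, then $B(y,s/2)\subset B(x,s)$, and hence $|\theta_H(y,s/2)-\frac12|\le2^{d+1}\delta$. So $y$ is within distance $C\delta l$ of $\partial H$. Consequently, $Q$ has at most $C\delta^{1-d}$ flat children.

Let $\mathcal Q_k$ be the family of all cubes of side $\delta^k$ which are reached from the unit cube by passing at most $k/N$ times to a child which is not flat. Then
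\[
\#\mathcal Q_k\le2^k(C\delta^{1-d})^k\delta^{-dk/N}\le(C_5\delta^{1-d})^k .
\]
If $x\in Y$, then $T(x,r)=o(\log(1/r))$. So, by (\ref{doubl}), the cube $Q_k(x)$ of side $\delta^k$ containing $x$ belongs to $\mathcal Q_k$ for all large $k$. The cubes $Q\in\mathcal Q_k$ with $\mu(Q)<(2C_5\delta^{1-d})^{-k}$ have total measure at most $2^{-k}$. By the Borel--Cantelli lemma, for almost every $x\in Y$ we thus have $\mu(Q_k(x))\ge(2C_5\delta^{1-d})^{-k}$ for all large $k$, whence
\[
\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le d-1+\frac{\log(2C_5)}{N\log2}.
\]
Letting $N\to\infty$ we finish the proof.
\end{proof}

\end{document}
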